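\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Bn}{B^\circ}
\newcommand{\PF}{\mathfrak P}
\newcommand{\VF}{\mathfrak V}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Qa}{\overline Q{}}
\newcommand{\pa}{\bar\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Ran}{Ran}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Splitting of Landau levels]{On the Splitting of Landau Levels
under Perturbations of Arbitrary Sign}
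\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded, compactly supported perturbations of the planar Landau
Hamiltonian, with no condition on their sign. For every nonzero electric
potential, and all coupling constants outside a set of Hausdorff dimension
zero, each Landau level has asymptotically $|\ln\lambda|/\ln|\ln\lambda|$
eigenvalues of its cluster at distance greater than $\lambda$. The same is
true for every nonzero magnetic perturbation of the Schr\"odinger operator,
for almost all couplings of its positive and negative parts.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the cluster of eigenvalues that forms around a
Landau level of the planar Schr\"odinger or Pauli operator when a constant
magnetic field $\Bn>0$ is perturbed by compactly supported magnetic and
electric fields. The perturbations may change sign in an arbitrary way.

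The unperturbed spectrum is an arithmetic progression of infinitely degenerate
eigenvalues, the Landau levels. A localized perturbation does not move the
essential spectrum \cite{Iw}, but eigenvalues may leave each level. Fix a
level, and let $N_+(\lambda)$ and $N_-(\lambda)$ count the eigenvalues of its
cluster lying more than $\lambda$ above and below it. Let
$\mu_1\ge\mu_2\ge\dots$ be the distances from the level to the eigenvalues that
have left it.

For electric potentials with power decay, $N_\pm$ obey a semiclassical formula
\cite{Rai}. Compactly supported potentials behave differently. Raikov and
Warzel \cite{RW} and Melgaard and Rozenblum \cite{MR} found that a potential
of constant sign gives
\begin{equation}\label{law}
N(\lambda):=N_+(\lambda)+N_-(\lambda)\sim
\Xi(\lambda):=\frac{|\ln\lambda|}{\ln|\ln\lambda|},\qquad\lambda\to0+,
\end{equation}
or, equivalently, $\ln\mu_n\sim-n\ln n$. Filonov and Pushnitski \cite{FP}
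refined this, under a mild regularity condition, to
\begin{equation}\label{cap}
\lim_{n\to\infty}(n!\,\mu_n)^{1/n}=\frac{\Bn}2\,\Cp(\supp V)^2,
\end{equation}
where $V$ is the potential and $\Cp$ is the logarithmic capacity.

Magnetic perturbations were taken up by Rozenblum and Tashchiyan \cite{RT}.
They bounded each of $N_\pm$ from above, and they obtained the asymptotics
when an effective potential, built from the two fields and their derivatives,
is nonnegative.\footnote{In \cite{RT} the function $\Xi$ carries a factor
$1/2$. We use the normalization that corresponds to $\mu_n\approx1/n!$, as in
\cite{PR}.} They singled out the removal of the sign condition as the main
difficulty, and traced it to Toeplitz operators with sign-changing symbols.
Luecking \cite{Lue} later showed that such an operator has infinite rank.
Pushnitski and Rozenblum \cite{PR} found the asymptotics of its singular
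numbers when the positive and negative parts of the symbol live on domains with
disjoint convex hulls, and Rozenblum \cite{Roz} treated radial symbols. The
cancellations can be substantial: by a result of Klopp and Raikov \cite{KR}, a
Landau level may remain an eigenvalue under a sign-changing potential. We know
of no published asymptotic formula for sign-changing perturbations that does
not rest on geometric restrictions.

We show that \eqref{law} needs no assumption on sign, smoothness or geometry,
once a null set of coupling constants is discarded. Let $V\ne0$ be any bounded
compactly supported potential. For all real $g$ outside a set of Hausdorff
dimension zero, the Landau Hamiltonian perturbed by $gV$ obeys \eqref{law} at
every level. If $V$ is nonzero almost everywhere in some domain and vanishes
outside it, then \eqref{cap} holds as well (Theorem~\ref{T:electric}). The
remaining coupling constants obey a defect relation, as in Nevanlinna theory:
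their relative losses of eigenvalues add up to at most one
(Theorem~\ref{T:defect}). For magnetic perturbations we prove that \eqref{law}
propagates from a single member to almost every member of a finite-dimensional
family (Theorem~\ref{T:family}). In particular, for \emph{every} bounded
compactly supported $b\ne0$, the Schr\"odinger operator with the field
$\Bn+g_1b_+-g_2b_-$ obeys \eqref{law} at all levels for almost all $(g_1,g_2)$.
Alternatively, one may keep both fields fixed and add almost any multiple of
one nonnegative bump to the potential (Corollary~\ref{C:magnetic}).

We do not estimate the indefinite Toeplitz operator itself. It is only the
first term of the effective Hamiltonian $T(g)$ of the level. In the electric
case the next term has a sign, and this makes $T(g)/g$ strictly decreasing in
$g$, whatever the sign of $V$. Each mode of the cluster can then be cancelled
only in a very short interval of couplings. This is an estimate of Wegner type
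\cite{Weg}. A related use of the coupling constant for sign-indefinite random
potentials is due to Klopp \cite{Kl} and Hislop and Klopp \cite{HK}, and the
comparison of $V$ with $-V$ has a precedent in \cite{DHKS}. In the magnetic
case monotonicity is lost, and we use the holomorphy of $T(g)$ instead. The
idea of spreading a lower bound over a holomorphic family of potentials comes
from the work of Christiansen and Hislop on resonances \cite{Chr,ChH}. Our
approximate eigenfunctions are made with creation operators, as in \cite{RT}.

Section~\ref{S:operators} introduces the operators. The effective Hamiltonian
is constructed in Section~\ref{S:effective}, and Section~\ref{S:toeplitz}
contains the estimates for Toeplitz-type operators. The main theorems are
stated and proved in Section~\ref{S:eigenvalues}. Four technical lemmas are
proved in Section~\ref{S:technical}.

The results have limits. They do not assert that the exceptional sets are
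empty, and for prescribed couplings we have only Theorem~\ref{T:defect}. The
asymptotic formulas concern the sum $N_++N_-$, not its two terms separately.
For a magnetic field that changes sign we need two coupling constants, and we
obtain \eqref{cap} in a variable field only at the lowest level.

\section{Schr\"odinger and Pauli operators with a perturbed field}
\label{S:operators}

We identify $\R^2$ with $\C$, write $\partial,\pa$ for the complex derivatives,
and put $D_r=\{|z|<r\}$. Let $\Kc$ be the space of real, bounded, measurable
functions with compact support. For $b\in\Kc$ set
\begin{gather*}
\psi(x)=\frac1{2\pi}\int b(y)\ln|x-y|\,dy,\qquad
\sigma=\frac1{2\pi}\int b(y)\,dy,\\
\Psi=\frac{\Bn}4|z|^2+\psi,\qquad A=(-\partial_2\Psi,\partial_1\Psi).
\end{gather*}
The magnetic field is $\Delta\Psi=\Bn+b$, and $\psi=\sigma\ln|z|+o(1)$ at
infinity. With the annihilation and creation operators $Q=\pa+(\pa\Psi)$ and
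$\Qa=-\partial+(\partial\Psi)$, and with $V\in\Kc$, we define in $L_2(\R^2)$
\[
\PF(b,V)=(-i\nabla-A)^2-\Bn-b+V=4\Qa Q+V .
\]
This is one component of the Pauli operator. The other component is
$\PF(b,V+2b)+2\Bn$, and the Schr\"odinger operator $(-i\nabla-A)^2+V$ is
$\PF(b,V+b)+\Bn$. So it is enough to study $\PF(b,V)$.

The difference $\PF(b,V)-\PF(0,0)$ is of first order in the unperturbed
magnetic gradient, with bounded coefficients that vanish at infinity. It is
therefore relatively compact (cf.\ \cite{Be}), and the essential spectrum
consists of the Landau levels $\Lambda_q=2q\Bn$, $q\ge0$. For a fixed $q$ we let
$N_\pm(\lambda)$ be the number of eigenvalues $\mu$ with
$\lambda<\pm(\mu-\Lambda_q)<\Bn$, counted with multiplicity. The numbers
$\mu_n$ are the values of $|\mu-\Lambda_q|\in(0,\Bn)$ in decreasing order,
continued by zeros if necessary.

The theorems are stated for any $\Bn$. A dilation reduces them to $\Bn=2$, and
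\emph{we assume $\Bn=2$ in all proofs and auxiliary statements}.

Call the pair $(b,q)$ \emph{solvable} if $b=0$ or $q=0$. In these cases
$\Lambda_q$ is an isolated eigenvalue of $\PF(b,0)$. (For $q=0$, the nonzero
spectrum is that of $4Q\Qa=\PF(b,2b)+2\Bn$, so it cannot accumulate at $0$.)
The eigenspace $\Lc$ consists of the functions
\begin{equation}\label{uf}
u_f=e^{-\Psi}(\bar z-\partial)^qf,\qquad
\|u_f\|^2=q!\int|f|^2e^{-2\Psi}dx<\infty,
\end{equation}
with entire $f$; see \cite[Section 2]{RT}. We denote by $\Pc_n\subset\Lc$ the
$n$-dimensional subspace that corresponds to polynomials $f$ of degree less
than $n$. For $b=0$ the functions
\[
\phi_{j,k}=(\pi j!\,k!)^{-1/2}e^{-|z|^2/2}(\bar z-\partial)^jz^k,
\qquad j,k\ge0,
\]
form an orthonormal basis of eigenfunctions. The function $\phi_{j,k}$ belongs
to the level $\Lambda_j$ and has angular momentum $k-j$.

For a compact operator $T$ we write $s_n(T)$ for the singular numbers. If
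$T=T^*$, then $n_\pm(\lambda;T)$ is the number of eigenvalues of $\pm T$ greater
than $\lambda$. The letters $C,c$ denote positive constants that do not depend on
$n$, $k$ or $\lambda$.

\section{The effective Hamiltonian}\label{S:effective}

\subsection{Reduction to the Landau subspace}
Fix a solvable pair $(b,q)$. Put $H_*=\PF(b,0)$ and $\Lambda=\Lambda_q$, and let
$P$ be the orthogonal projection onto $\Lc$. The spectrum of $H_*$ is countable,
so $H_*$ has an orthonormal basis of eigenfunctions. We fix one, taking
$\{\phi_{j,k}\}$ if $b=0$. Consider a family
\[
H(g)=H_*+\VF(g),\qquad L(g)=H(g)-\Lambda,\qquad g\in\C^m,
\]
where $\VF(g)$ is a polynomial in $g$ with symmetric $H_*$-compact
coefficients. We use only families for which $H(g)$ is, for real $g$, unitarily
equivalent to an operator of Section~\ref{S:operators}.

Let $J$ be the projection onto finitely many basis vectors orthogonal to $\Lc$.
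Put $E=P+J$ and $R=(H_*-\Lambda)^{-1}(1-E)$. Given $\rho>0$, we call $J$
\emph{admissible} if $\|\VF(g)R\|\le1/2$ for $|g|\le\rho$. By compactness,
admissible projections exist, and they stay admissible when enlarged. For
$|g|\le\rho$ the operator $G(g)=R(1+\VF(g)R)^{-1}$ vanishes on $\Ran E$ and
inverts $(1-E)L(g)(1-E)$ on $\Ran(1-E)$. The \emph{effective Hamiltonian} is
\[
T(g)=E\,(L-LGL)\,E .
\]
It is a compact operator in $\Ran E$, holomorphic in $g$ and self-adjoint for
real $g$. Since $L-LGL$ vanishes on the functions $(1-E)v$ and has range in
$\Ran E$,
\begin{equation}\label{TE}
TEv=Lv-LGLv\qquad\text{for all $v$ in the domain of $H_*$.}
\end{equation}

\begin{proposition}\label{P:count}
For real $g$ with $|g|\le\rho$, the counting functions of $H(g)$ satisfy
\[
n_\pm(C\lambda;T(g))-C\le N_\pm(\lambda)\le n_\pm(\lambda;T(g))+C .
\]
\end{proposition}

\begin{proof}
Let $L_1=(1-E)L(1-E)$, acting in $\Ran(1-E)$, and let $M=(1-E)LE$. Choose
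$c\in(0,\Bn)$ so that $[-c,c]$ lies in the resolvent set of $L_1$. The compact
operators $T_t=ELE-M^*(L_1-t)^{-1}M$, $|t|\le c$, satisfy $T_0=T$ and
$-C\le dT_t/dt\le0$. By the Schur complement formula,
$\dim\ker(L-t)=\dim\ker(T_t-t)$.

Let $\kappa_j(t)$ be the $j$-th positive eigenvalue of $T_t$, or zero if there is
none. It is continuous and nonincreasing in $t$. Hence the number of
eigenvalues of $L$ in $(\lambda,c]$ is the number of $j$ with
$\kappa_j(\lambda)>\lambda$ and $\kappa_j(c)\le c$. Only finitely many $j$
violate the last condition, and $L$ has finitely many eigenvalues in $(c,\Bn)$.
It remains to note that $\kappa_j(0)-C\lambda\le\kappa_j(\lambda)\le\kappa_j(0)$.
The proof for $N_-$ is symmetric.
\end{proof}

Thus $\mu_n$ and $s_n(T(g))$ are comparable up to a constant factor and a
bounded shift of the index. Neither affects \eqref{law} or the upper and lower
limits of $(n!\,\mu_n)^{1/n}$.

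\subsection{Monotonicity in the electric coupling}
Let $\VF(g)=gV$ with $V\in\Kc$, and let $K$ be the essential support of $V$.
Then
\begin{equation}\label{X}
PT(g)P=g\,PX(g)P,\qquad X(g)=(1+gVR)^{-1}V .
\end{equation}
For real $g$ the operator $X(g)$ is bounded and self-adjoint, and
$X(g)=1_KX(g)1_K$. The difference $T(g)-PT(g)P$ has rank at most
$2\operatorname{rank}J$. Put
\[
\|w\|_{-1}=\|(H_*+1)^{-1/2}w\| .
\]
The reduced resolvent $R$ is not positive when $q\ge1$. The next lemma, proved
in Section~\ref{S:technical}, shows that compactly supported functions do not
feel its negative part if $J$ is well chosen.

\begin{lemma}\label{L:positive}
For every $\rho$ there is an admissible $J$ such that
$(Rw,w)\ge c\|w\|_{-1}^2$ for all $w\in L_2$ supported in $K$.
\end{lemma}

\begin{proposition}\label{P:monotone}
With this $J$, for all $u\in\Lc$ and $-\rho\le g\le\rho$,
\[
\frac d{dg}\,(X(g)u,u)\le-c\,\|Vu\|_{-1}^2 .
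\]
\end{proposition}

\begin{proof}
By \eqref{X}, $dX/dg=-XRX$. The function $w=X(g)u$ is supported in $K$, so the
derivative equals $-(Rw,w)\le-c\|w\|_{-1}^2$. On the other hand $Vu=w+gVRw$ and
$\|Rw\|\le C\|w\|_{-1}$, whence $\|Vu\|_{-1}\le C\|w\|_{-1}$.
\end{proof}

\subsection{Approximate eigenfunctions for magnetic families}\label{SS:magn}
Now let $H_*=\PF(0,0)$, and let $(b_g,V_g)\in\Kc\times\Kc$ depend affinely on
$g\in\R^m$. All these functions are supported in one disc $D_{r_0}$. Outside this
disc $\psi-\sigma\ln|z|$ has a single-valued harmonic conjugate that vanishes at
infinity. Cutting off this conjugate gives a gauge transformation, linear in
$b$, after which the perturbation of the vector potential equals
$\sigma(-x_2,x_1)/|x|^2$ for $|z|\ge2r_0$. Let $H(g)$ be $\PF(b_g,V_g)$ in this
gauge. It is a polynomial in $g$, and we extend it to $g\in\C^m$. For
$|z|\ge2r_0$,
\[
H(g)=4\Qa_\sigma Q_\sigma,\quad
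Q_\sigma=\pa+\frac z2+\frac\sigma{2\bar z},\quad
\Qa_\sigma=-\partial+\frac{\bar z}2+\frac\sigma{2z},
\]
where $\sigma=\sigma(g)$ may be complex. Here $[Q_\sigma,\Qa_\sigma]=1$, and
$Q_\sigma$ annihilates $z^k|z|^{-\sigma}e^{-|z|^2/2}$. Applying $\Qa_\sigma^q$
to this function we get an exact solution of $L(g)v=0$ in $|z|\ge2r_0$. Take a
smooth radial function $\chi$, equal to $0$ for $|z|\le2r_0$ and to $1$ for
$|z|\ge3r_0$, and put, for $k\ge1$,
\[
v_k=v_k(g)=\frac{\chi(z)}{\sqrt{\pi q!\,k!}}
\Bigl(\frac k{|z|^2}\Bigr)^{\sigma/2}e^{-|z|^2/2}
\Bigl(\bar z+\frac\sigma z-\partial\Bigr)^qz^k .
\]
Both $v_k$ and $Lv_k$ have angular momentum $k-q$, and $Lv_k$ is supported in
$\overline{D}_{3r_0}$.

\begin{lemma}\label{L:quasi}
As $k\to\infty$, uniformly in $|g|\le\rho$, we have $\|v_k-\phi_{q,k}\|\to0$ and
\[
\|Lv_k\|\le\frac{(3r_0)^ke^{o(k)}}{\sqrt{k!}},\qquad
\|v_k\|_{L_2(D_r)}=\frac{r^ke^{o(k)}}{\sqrt{k!}}\quad\text{for fixed }r>3r_0 .
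\]
\end{lemma}

The proof is given in Section~\ref{S:technical}. The range of $J$ contains only
finitely many angular momenta. Hence there is $k_0$ such that
\begin{equation}\label{Ev}
Ev_k=\gamma_k\phi_{q,k},\qquad \tfrac12\le|\gamma_k|\le2,\qquad k\ge k_0 .
\end{equation}
We measure the size of $T(g)$ by
\[
\Sigma_n(g)=\sum_{j=1}^n\ln\bigl(j!\,s_j(T(g))\bigr).
\]

\begin{proposition}\label{P:upper}
For all $n$ and all complex $g$ with $|g|\le\rho$ we have $\Sigma_n(g)\le Cn^2$.
\end{proposition}

\begin{proof}
Put $v_l'=v_l(\bar g)$. Since $L(g)^*=L(\bar g)$, formula \eqref{TE} gives
\[
(TEv_k,Ev_l')=(Lv_k,v_l')-(GLv_k,L(\bar g)v_l').
\]
By Lemma~\ref{L:quasi} and \eqref{Ev},
$|(T\phi_{q,k},\phi_{q,l})|\le C^{k+l}/\sqrt{k!\,l!}$ for $k,l\ge k_0$. So, up to
an operator of fixed finite rank $r$, the operator $T$ equals $YZY$, where $Y$ is
diagonal with entries $(2C)^k/\sqrt{k!}$ and $Z$ is uniformly bounded. The
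product $s_1\cdots s_n$ is the norm of the $n$-th exterior power, so it is
submultiplicative. Therefore
\[
\prod_{j\le n}s_j(T)\le\|T\|^r\,\|Z\|^{n-r}\prod_{j\le n-r}s_j(Y)^2
\le C^{n^2}\prod_{j\le n}\frac1{j!}
\]
for $n>r$. For $n\le r$ the claim follows from the boundedness of $T$.
\end{proof}

\section{Toeplitz-type operators}\label{S:toeplitz}

Let $(b,q)$ be solvable, let $V\in\Kc$ be nonzero, and let $K$ be its essential
support. We say that $V$ \emph{fills its support} if $K$ is the closure of an
open set $O$ with finitely many components and $V\ne0$ almost everywhere in $O$.
No regularity of $\partial O$ is required.

The expression $\|Vu\|_{-1}$ is a Hilbert norm on $\Pc_n$. We compare it with
the other norms by means of
\begin{gather*}
\alpha_n=\min_{u\in\Pc_n\setminus0}\frac{\|Vu\|_{-1}^2}{\|u\|^2},\qquad
\beta_n=\max_{u\in\Pc_n\setminus0}\frac{\|u\|_{L_2(K)}^2}{\|Vu\|_{-1}^2},\\
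\delta_n=\sup_{u\in\Lc\setminus0}\ \min_{w\in\Pc_n}
\frac{\|u-w\|_{L_2(K)}^2}{\|u\|^2}.
\end{gather*}

\begin{lemma}\label{L:poly}
We have $\alpha_n\ge C^{-n}/n!$, $\beta_n\le C^n$ and $\delta_n\le C^n/n!$. If
$V$ fills its support, then
\[
\alpha_n\ge e^{o(n)}\frac{\Cp(K)^{2n}}{n!},\qquad\beta_n\le e^{o(n)},\qquad
\delta_n\le e^{o(n)}\frac{\Cp(K)^{2n}}{n!}.
\]
\end{lemma}

The proof is postponed to Section~\ref{S:technical}. The lemma allows us to pass
from finite matrices to operators in $\Lc$.

\begin{proposition}\label{P:toeplitz}
Let $X=1_KX1_K$ be a bounded self-adjoint operator, and let $\eta>0$. Let
$\tau_{n,1}\ge\dots\ge\tau_{n,n}$ be the eigenvalues of the form $(Xu,u)$ on
$\Pc_n$ with respect to the form $\|Vu\|_{-1}^2$.
\begin{enumerate}
\item If $k$ of the numbers $\pm\tau_{n,j}$ are at least $\eta$, then $\pm PXP$ has
at least $k$ eigenvalues in $[\eta\alpha_n,\infty)$.
\item If $|\tau_{n,j}|\ge\eta$ for all $j$, then
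\[
s_n(PXP)\ge\eta\alpha_n,\qquad
s_{n+1}(PXP)\le\bigl(\|X\|+\|X\|^2\beta_n/\eta\bigr)\delta_n .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
On a $k$-dimensional subspace of $\Pc_n$ we have
$\pm(Xu,u)\ge\eta\|Vu\|_{-1}^2\ge\eta\alpha_n\|u\|^2$. The min-max principle gives
(1), and the first inequality in (2) follows by using both signs.

Let $\Pi$ be the orthogonal projection onto $1_K\Pc_n$, and let $X_n=\Pi X\Pi$ act
in $\Ran\Pi$. The same min-max argument, with $\|u\|_{L_2(K)}$ in place of
$\|u\|$, shows that $\|X_n^{-1}\|\le\beta_n/\eta$. The operator
$X'=X-X\Pi X_n^{-1}\Pi X$ differs from $X$ by an operator of rank $n$, and
$X'\Pi=\Pi X'=0$. Hence
$\|PX'P\|\le\|X'\|\,\|(1-\Pi)1_KP\|^2=\|X'\|\delta_n$.
\end{proof}

We also need the Toeplitz-type operator that describes a magnetic perturbation
to first order.

\begin{proposition}\label{P:first}
Let $H_*=\PF(0,0)$ and $T_1=P\,\frac d{dt}\PF(tb,tV)\big|_{t=0}\,P$. Suppose that
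$b,V\in\Kc$ are nonnegative, and that either $V\ne0$, or $b\ne0$ and $q\ge1$.
Then $s_n(T_1)\ge C^{-n}/n!$.
\end{proposition}

\begin{proof}
Let $Q,\Qa$ be the unperturbed operators. For a polynomial $f$ put
$u_j=(j!)^{-1/2}\Qa^j(fe^{-|z|^2/2})$. These functions have equal norms, and
\[
(T_1u_q,u_q)=8\operatorname{Re}\int(\pa\psi)\,u_q\overline{Qu_q}\,dx
+\int V|u_q|^2dx .
\]
We have $\partial(u\bar v)=u\overline{Qv}-(\Qa u)\bar v$, together with
$Qu_j=\sqrt j\,u_{j-1}$ and $\Qa u_j=\sqrt{j+1}\,u_{j+1}$. A telescoping sum gives
$\partial\sum_{j<q}|u_j|^2=-u_q\overline{Qu_q}$. Integrating by parts, we obtain
\[
(T_1u_q,u_q)=\int V|u_q|^2dx+2\sum_{j<q}\int b\,|u_j|^2dx .
\]
This is at least $c\|Vu_q\|_{-1}^2$, and at least $c\|bu_0\|_{-1}^2$ if $q\ge1$.
Now apply the bound for $\alpha_n$, at the level $q$ or at the level $0$.
\end{proof}

The operator $T_1$ is the same in the gauge of Section~\ref{SS:magn}. Indeed,
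the change of gauge adds to the derivative a commutator with $H_*$, which is
annihilated by the two factors $P$.

\section{Perturbed eigenvalues}\label{S:eigenvalues}

\subsection{Electric coupling}
The first two theorems cover all levels when the magnetic field is constant,
and the lowest level for an arbitrary $b\in\Kc$.

\begin{theorem}\label{T:electric}
Let $V\in\Kc$ be nonzero, and let $b=0$ or $q=0$. There is a set $Z\subset\R$ of
Hausdorff dimension zero such that, for $g\notin Z$, the eigenvalues of
$\PF(b,gV)$ near $\Lambda_q$ satisfy
\begin{equation}\label{twosided}
0<\liminf_{n\to\infty}(n!\,\mu_n)^{1/n}\le
\limsup_{n\to\infty}(n!\,\mu_n)^{1/n}<\infty .
\end{equation}
In particular \eqref{law} holds. If $V$ fills its support, then \eqref{cap} holds
for $g\notin Z$.
\end{theorem}

For $b=0$ one set $Z$ serves all levels, since a countable union of sets of
dimension zero has dimension zero.

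\begin{proof}
Fix an integer $\rho$ and take $J$ from Lemma~\ref{L:positive}. Let
$\tau_{n,j}(g)$ be the numbers of Proposition~\ref{P:toeplitz} for $X=X(g)$. By
Proposition~\ref{P:monotone} and the min-max principle,
\begin{equation}\label{speed}
\tau_{n,j}(g_1)-\tau_{n,j}(g_2)\ge c\,(g_2-g_1),\qquad-\rho\le g_1<g_2\le\rho,
\end{equation}
with $c$ independent of $n$ and $j$. Hence the set
\[
Z_n=\bigl\{g\in[-\rho,\rho]:\ \min_j|\tau_{n,j}(g)|<e^{-\sqrt n}\bigr\}
\]
is covered by $n$ intervals of length $Ce^{-\sqrt n}$. The series
$\sum ne^{-s\sqrt n}$ converges for every $s>0$. So the points that lie in
infinitely many $Z_n$ form a set of Hausdorff dimension zero. Let $Z$ be the
union of these sets over $\rho$, together with $g=0$.

Let $g\notin Z$ and $|g|\le\rho$. For large $n$,
Proposition~\ref{P:toeplitz}(2) applies with $\eta=e^{-\sqrt n}$ and gives
\[
s_n(PX(g)P)\ge e^{-\sqrt n}\alpha_n,\qquad
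s_{n+1}(PX(g)P)\le Ce^{\sqrt n}(1+\beta_n)\delta_n .
\]
By \eqref{X}, the operator $T(g)$ differs from $gPX(g)P$ by an operator of
finite rank. Both assertions now follow from Lemma~\ref{L:poly} and
Proposition~\ref{P:count}.
\end{proof}

Taking $V=b$ and $q=0$ we cover the lowest level of the operator
$(-i\nabla-A)^2-\frac\gamma2(\Bn+b)$, for every $b\ne0$ and all gyromagnetic
ratios $\gamma$ outside a set of dimension zero.

The next theorem has no exceptional set. We write $N_\pm(\lambda;g)$ and
$N(\lambda;g)$ for the counting functions of $\PF(b,gV)$.

\begin{theorem}\label{T:defect}
Let $V\in\Kc$ be nonzero, and let $b=0$ or $q=0$. For any nonzero
$g_1<g_2<\dots<g_m$, $m\ge2$,
\begin{gather}
\limsup_{\lambda\to0+}\ \sum_{i=1}^m
\Bigl(1-\frac{N(\lambda;g_i)}{\Xi(\lambda)}\Bigr)_+\le1,\label{defect}\\
\liminf_{\lambda\to0+}\
\frac{N_{\sgn g_1}(\lambda;g_1)+N_{-\sgn g_2}(\lambda;g_2)}{\Xi(\lambda)}\ge1 .
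\label{pair}
\end{gather}
\end{theorem}

By \eqref{defect}, the defects
$\delta(g)=\bigl(1-\limsup_{\lambda\to0+}N(\lambda;g)/\Xi(\lambda)\bigr)_+$
satisfy
\[
\sum_{g\ne0}\delta(g)\le1 .
\]
With $g_1=-1$ and $g_2=1$, inequality \eqref{pair} says that the potentials $V$
and $-V$ together push at least $(1-o(1))\,\Xi(\lambda)$ eigenvalues more than
$\lambda$ \emph{below} the level.

\begin{proof}
Take $\rho\ge\max|g_i|$, and put $\eta=\frac c2\min_i(g_{i+1}-g_i)$ with $c$ from
\eqref{speed}. For each $j$, the inequality $|\tau_{n,j}(g_i)|<\eta$ holds for at
most one $i$. Also, either $\tau_{n,j}(g_1)\ge\eta$ or $\tau_{n,j}(g_2)\le-\eta$.
We apply Proposition~\ref{P:toeplitz}(1), Lemma~\ref{L:poly} and
Proposition~\ref{P:count}, keeping in mind the factor $g$ in \eqref{X}. They show
that, whenever $\lambda\le C^{-n}/n!$,
\[
\sum_i\bigl(n-N(\lambda;g_i)\bigr)_+\le n+C,\qquad
N_{\sgn g_1}(\lambda;g_1)+N_{-\sgn g_2}(\lambda;g_2)\ge n-C .
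\]
The largest such $n$ is asymptotic to $\Xi(\lambda)$.
\end{proof}

\begin{remark}
The argument extends to a constant field of full rank in $\R^{2d}$. After a
rescaling of the coordinates, a Landau subspace is an orthogonal sum of finitely
many, say $\kappa$, spaces of the form \eqref{uf}, with $q$ a multi-index and $f$
entire in $\C^d$; see \cite{MR}. Polynomials of degree less than $n$ give a
space $\Pc_n$ of dimension $d_n=\kappa\binom{n+d-1}{d}$.
Propositions~\ref{P:count}, \ref{P:monotone} and \ref{P:toeplitz} carry over, with
$d_n$ eigenvalues in place of $n$. The first three bounds of Lemma~\ref{L:poly}
carry over too. Those for $\alpha_n$ and $\beta_n$ follow from the analogue of
\eqref{remez} below, since $|p(z)|\le(C+C|z|)^{\deg p}\sup_\Dc|p|$, and the one
for $\delta_n$ follows by truncating the Taylor series. Hence, for every bounded
compactly supported $V\ne0$ and all $g$ outside a set of dimension zero,
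$N(\lambda;g)\sim\kappa\,\Xi(\lambda)^d/d!$.
\end{remark}

\subsection{Magnetic coupling}
We turn to arbitrary levels in a variable field.

\begin{theorem}\label{T:family}
Let $q\ge0$, and let $(b_g,V_g)\in\Kc\times\Kc$ depend affinely on $g\in\R^m$.
Suppose that one of the following conditions holds.
\begin{enumerate}
\item[(a)] For one value of $g$, the eigenvalues of $\PF(b_g,V_g)$ near
$\Lambda_q$ satisfy $\liminf(n!\,\mu_n)^{1/n}>0$.
\item[(b)] Along some line $g=g_0+tg_1$ we have $(b_g,V_g)=(tb,tV)$, where
$b,V\ge0$, and either $V\ne0$, or $b\ne0$ and $q\ge1$.
\item[(c)] Along some line $g=g_0+tg_1$ we have $(b_g,V_g)=(b,V+tW)$, where $b$
and $V$ are arbitrary, $W\ge0$, and $W\ge c>0$ on some disc.
\end{enumerate}
Then $\PF(b_g,V_g)$ satisfies \eqref{law} at $\Lambda_q$ for almost every
$g\in\R^m$.
\end{theorem}

We use the following form of Cartan's minimum modulus estimate. It is proved in
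Section~\ref{S:technical}.

\begin{lemma}\label{L:cartan}
Let $\Phi$ be holomorphic in the ball $|g|<20\rho_0$ of $\C^m$, with
$|\Phi|\le1$. Suppose that $|\Phi(g_*)|\ge e^{-M}$ at some point with
$|g_*|\le\rho_0$. Then, for $0<\eta<1/2$, the set of real $g$ with
$|g|\le\rho_0$ and $\ln|\Phi(g)|<-CM\ln(1/\eta)$ has measure at most $C\eta$.
Here $C$ depends only on $m$ and $\rho_0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:family}]
We work in the setting of Section~\ref{SS:magn}. Let $\rho_0$ be any
sufficiently large number, put $\rho=20\rho_0$, and fix an admissible $J$.

\textbf{A lower bound at one point.} We claim that for each $n$ there is
$g^{(n)}\in\C^m$ with
\begin{equation}\label{good}
|g^{(n)}|\le\rho_0,\qquad\Sigma_n(g^{(n)})\ge-Cn^2 .
\end{equation}
In case (a) this follows from Proposition~\ref{P:count}.

In case (b) we have $PT(g_0+tg_1)P=tT_1+O(t^2)$. Apply the maximum principle in
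$|t|\le1$ to the $n$-th exterior power of $t^{-1}PT(g_0+tg_1)P$. It yields $t$
with $|t|=1$ and $\prod_{j\le n}s_j(T(g_0+tg_1))\ge\prod_{j\le n}s_j(T_1)$. Now
Proposition~\ref{P:first} gives \eqref{good}.

In case (c) we take $g^{(n)}=g_0+ig_1$, so that $L=L(g_0)+iW$. Let $r=4r_0$, and
consider
\[
v=\sum_{k_1\le k<k_1+n}x_kv_k,\qquad\phi=Ev,\qquad u=v-GLv,
\]
where $k_1\ge k_0$ is fixed. By \eqref{Ev}, the vectors $\phi$ fill an
$n$-dimensional space. By \eqref{TE}, $Lu=T\phi$, and also $Eu=\phi$. Hence
\begin{equation}\label{imag}
\int W|u|^2dx=\operatorname{Im}(Lu,u)=\operatorname{Im}(T\phi,\phi)
\le\|T\phi\|\,\|\phi\| .
\end{equation}
Different angular momenta are orthogonal on every disc $D_s$. So
Lemma~\ref{L:quasi} shows that $\|GLv\|\le\frac12\|v\|_{L_2(D_r)}$ if $k_1$ is
large enough, and then that
\begin{equation}\label{doubling}
\|u\|_{L_2(D_r)}\ge\frac{C^{-n}}{\sqrt{n!}}\,\|\phi\|,\qquad
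\|u\|_{L_2(D_{2r})}\le C^n\|u\|_{L_2(D_r)} .
\end{equation}
Let $\omega\subset D_r$ be a disc on which $W\ge c$. The operator $L$ is $-\Delta$
plus lower order terms with locally bounded coefficients. For such operators
the standard propagation of smallness inequality \cite[Chapter 5]{LLR}, combined
with the Caccioppoli inequality, states that for some $\theta\in(0,1)$
\[
\|u\|_{L_2(D_r)}\le C\bigl(\|u\|_{L_2(\omega)}+\|Lu\|\bigr)^\theta
\bigl(\|u\|_{L_2(D_{2r})}+\|Lu\|\bigr)^{1-\theta}.
\]
Together with the second estimate in \eqref{doubling}, it gives
$\|u\|_{L_2(D_r)}\le C^n(\|u\|_{L_2(\omega)}+\|Lu\|)$. By \eqref{imag} and the
boundedness of $T$, the right-hand side is at most
$C^n(\|T\phi\|\,\|\phi\|)^{1/2}$. The first estimate in \eqref{doubling} now
yields $\|T\phi\|\ge C^{-n}\|\phi\|/n!$. Thus $s_n(T)\ge C^{-n}/n!$ for every $n$,
and \eqref{good} follows.

\textbf{Passage to almost every point.} Choose unit vectors $\xi_n,\xi_n'$ in the
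$n$-th exterior power of $\Ran E$ on which $\bigwedge^nT(g^{(n)})$ attains its
norm. With the constant $C$ of Proposition~\ref{P:upper}, put
\[
\Phi_n(g)=e^{-Cn^2}\Bigl(\prod_{j\le n}j!\Bigr)
\Bigl(\textstyle\bigwedge^nT(g)\,\xi_n,\xi_n'\Bigr).
\]
This function is holomorphic, and $\ln|\Phi_n|\le\Sigma_n-Cn^2\le0$. By
\eqref{good}, $\ln|\Phi_n(g^{(n)})|\ge-C'n^2$. We apply Lemma~\ref{L:cartan} with
$n=n_k=\lceil e^{\sqrt k}\rceil$ and $\eta=k^{-2}$. By the Borel--Cantelli lemma,
for almost every real $g$ with $|g|\le\rho_0$ and all large $k$,
\[
-Cn_k^2\ln\ln n_k\le\Sigma_{n_k}(g)\le Cn_k^2 .
\]
Fix such a $g$, and put $S_n=\sum_{j\le n}\ln s_j(T(g))$. Then
$S_n\sim-\frac12n^2\ln n$ along the sequence $n_k$. Since $S_n$ is eventually
decreasing and $n_{k+1}/n_k\to1$, the same relation holds along all integers.
The singular numbers decrease, so for $h=[\varepsilon n]$
\[
\frac{S_{n+h}-S_n}h\le\ln s_n(T(g))\le\frac{S_n-S_{n-h}}h .
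\]
Letting $n\to\infty$ and then $\varepsilon\to0$, we get
$\ln s_n(T(g))\sim-n\ln n$. By Proposition~\ref{P:count} this is \eqref{law}.
Finally, $\rho_0$ can be taken arbitrarily large.
\end{proof}

We write $b_\pm=(|b|\pm b)/2$.

\begin{corollary}\label{C:magnetic}
Let $b,V\in\Kc$. The magnetic Schr\"odinger operator satisfies \eqref{law} at
every Landau level in each of the following situations.
\begin{enumerate}
\item The field is $\Bn+g_1b_+-g_2b_-$ with $b\ne0$, and there is no potential,
for almost all $(g_1,g_2)\in\R^2$.
\item The field is $\Bn+g_1b$, and the potential is $g_2V$ with $V\ne0$, for almost
all $(g_1,g_2)\in\R^2$.
\item The field is $\Bn+b$, and the potential is $V+gW$, for almost all $g\in\R$.
Here $W\in\Kc$ is any nonnegative function with a positive lower bound on some
disc.
\end{enumerate}
The same is true for both components of the Pauli operator, except for the zero
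level in case {\rm(1)}, which does not split.
\end{corollary}

\begin{proof}
Up to a shift, the three operators have the form $\PF(b',V'+\nu b')$ with
$\nu=0,1,2$, where $b'$ is the perturbation of the field and $V'$ is the
potential. In case (1), the line $g_1=-g_2=t$ carries the pairs
$(t|b|,t\nu|b|)$, so condition (b) holds unless $\nu=q=0$. In case (2),
Theorem~\ref{T:electric} on the line $g_1=0$ gives condition (a). Case (3) is
condition (c).
\end{proof}

\section{Proofs of technical lemmas}\label{S:technical}

\begin{proof}[Proof of Lemma~\ref{L:positive}]
Let $\mathcal X$ be the completion of $L_2(K)$ in the norm $\|\cdot\|_{-1}$. Its
elements are distributions supported in $K$. A spectral projection of $H_*$ for
a bounded set maps $L_2$ boundedly into $H^2_{\rm loc}$. By Rellich's theorem and
duality, it is compact as an operator from $\mathcal X$ to $L_2$.

Start with any admissible $J$. Let $P_-$ be the spectral projection of $H_*$ for
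$(-\infty,\Lambda)$, and put $\Pi=P_-+P+J(1-P_-)$. Then $\Pi$ is compact on
$\mathcal X$, and its range is a sum of subspaces of finitely many eigenspaces.

Suppose that $w\in\mathcal X$ and $w=\Pi w$. The components of $w$ in these
eigenspaces are obtained by applying polynomials in $H_*$ to $w$. So they are
compactly supported eigenfunctions, and they vanish by unique continuation.
Thus $1-\Pi$ is injective on $\mathcal X$. By compactness of $\Pi$, it is bounded
below there. Therefore
\[
(R(1-P_-)w,w)=((H_*-\Lambda)^{-1}(1-\Pi)w,w)\ge\|(1-\Pi)w\|_{-1}^2
\ge2c\|w\|_{-1}^2 .
\]
Now add to $J$ finitely many basis vectors from $\Ran P_-$. This keeps $J$
admissible and does not change $R(1-P_-)$. Since $P_-$ is compact on $\mathcal X$,
we can achieve $|(RP_-w,w)|\le c\|w\|_{-1}^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:quasi}]
Put $x=|z|^2$. The operator $\sigma/z-\partial$ commutes with $\bar z$ and sends
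$z^k$ to $-(k-\sigma)z^{k-1}$. Hence
\[
\Bigl(\bar z+\frac\sigma z-\partial\Bigr)^qz^k=z^{k-q}\ell(x,k-\sigma),\qquad
\ell(x,\kappa)=\frac{d^q}{dt^q}\Bigl(e^{tx}(1-t)^\kappa\Bigr)\Big|_{t=0}.
\]
For bounded $x$ we have $\ell(x,k-\sigma)=(-k)^q(1+o(1))$, and the derivative in
$x$ is $O(k^q)$. This gives the estimate for $\|v_k\|_{L_2(D_r)}$. It also gives
the estimate for $Lv_k$, which arises only from the commutator of $L$ with
$\chi$.

Let $y=1+|x-k|/\sqrt k$. On the circle $|t|=1/(y\sqrt k)$ the function
$e^{tx}(1-t)^k$ is bounded, and $(1-t)^{-\sigma}-1=O(|t|)$. By Cauchy's estimate,
\[
|\ell(x,k)|\le C(y\sqrt k)^q,\qquad
|\ell(x,k-\sigma)-\ell(x,k)|\le C(y\sqrt k)^{q-1}.
\]
Consequently $\|v_k-\phi_{q,k}\|^2$ is at most a constant times the mean value of
\[
y^{2q}\Bigl(\bigl|\chi\,(k/x)^{\sigma/2}-1\bigr|^2
+k^{-1}\bigl|(k/x)^{\sigma/2}\bigr|^2\Bigr)
\]
with respect to the probability measure $x^{k-q}e^{-x}dx/(k-q)!$. For this gamma
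distribution $x/k\to1$ in probability, and every fixed moment of $y$, $x/k$ and
$k/x$ stays bounded as $k\to\infty$. So the mean value tends to zero, uniformly
for bounded $\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:poly}]
Let $f$ be a polynomial of degree less than $n$, and let
$p=(\bar z-\partial)^qf$, so that $u_f=e^{-\Psi}p$.

\emph{Step 1.} Let $\Dc$ be a closed disc. The Remez inequality of Brudnyi and
Ganzburg \cite{BG} states that, if $S\subset\Dc$ has measure at least
$\vartheta|\Dc|$, then every polynomial $p$ in two real variables satisfies
$\sup_\Dc|p|\le e^{\kappa\deg p}\sup_S|p|$. Here $\kappa=\kappa(\vartheta)>0$ tends to
zero as $\vartheta\to1$.

Put $U=Ve^{-\Psi}$, and let $0<\vartheta<|\{V\ne0\}\cap\Dc|/|\Dc|$. By the theorems
of Lebesgue and Egorov, we can choose a compact set $S$ of measure at least
$\vartheta|\Dc|$ in the interior of $\Dc$ with two properties. First, $|U|\ge c$
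on $S$. Second, the mean of $|U-U(x)|$ over the disc $|y-x|<r$ tends to zero as
$r\to0$, uniformly in $x\in S$.

Normalize $\sup_\Dc|p|=1$, and pick $x\in S$ with $|p(x)|\ge e^{-\kappa(n+q)}$. Put
$r=e^{-2\kappa n}$. By Markov's inequality $|\nabla p|\le Cn^2$ on $\Dc$, so
$p(y)=p(x)(1+o(1))$ for $|y-x|<r$. We test $Vu_f=Up$ against $h((\cdot-x)/r)$,
where $h\in C_0^\infty(D_1)$ is fixed, nonnegative and nonzero. These test
functions are bounded in the form norm of $H_*$. Hence
$\|Vu_f\|_{-1}\ge cr^2|p(x)|$ for large $n$, that is,
\begin{equation}\label{remez}
\sup_\Dc|p|\le Ce^{5\kappa n}\|Vu_f\|_{-1}.
\end{equation}
Since $f=\pa^qp/q!$, Markov's inequality gives
$\sup_\Dc|f|\le e^{6\kappa n}\|Vu_f\|_{-1}$ for large $n$.

\emph{Step 2.} For a compact set $Y$ of positive capacity, let $\mathsf g_Y$ be the
Green function with pole at infinity. Bernstein's lemma \cite[Section 5.5]{Ran}
states that $|f(z)|\le e^{n\mathsf g_Y(z)}\sup_Y|f|$. Taking $Y=\Dc$, we obtain for
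any bounded neighbourhood $\Omega$ of $K$
\begin{equation}\label{omega}
\sup_\Omega|f|\le C^n\|Vu_f\|_{-1}.
\end{equation}

Suppose now that $V$ fills its support. Then $\kappa$ can be taken arbitrarily
small for every closed disc in $O$. Given a small $\delta>0$, let $Y\subset O$ be
a finite union of closed discs whose part in each component of $O$ is connected
and $\delta$-dense in that component. The Green function of a continuum of
diameter $d$ is at most $C(s/d)^{1/2}$ at distance $s$ from it. So
$\mathsf g_Y\le C\sqrt\delta$ on the $\delta$-neighbourhood of $K$. It follows that,
for every $\varepsilon>0$, the bound \eqref{omega} holds with $e^{\varepsilon n}$ in
place of $C^n$, for a suitable $\Omega$ and large $n$.

By Cauchy's estimates $\|u_f\|_{L_2(K)}\le C_\Omega\sup_\Omega|f|$. Both bounds for
$\beta_n$ follow.

\emph{Step 3.} The function $\mathsf g_K$ is locally bounded, and
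$\mathsf g_K(z)=\ln|z|-\ln\Cp(K)+o(1)$ at infinity. Also
$e^{-2\Psi}\le C(1+|z|)^Ce^{-|z|^2}$. Inserting Bernstein's lemma into
\eqref{uf}, we get
\[
\|u_f\|^2\le e^{o(n)}\,n!\,\Cp(K)^{-2n}\sup_K|f|^2 .
\]
With Step 2 this proves both bounds for $\alpha_n$.

\emph{Step 4.} Let $f$ be entire, with $\|u_f\|=1$. The mean value inequality on
discs of radius $(1+|\zeta|)^{-1}$ gives
$|f(\zeta)|\le C(1+|\zeta|)^Ce^{|\zeta|^2/2}$. Let $K'$ be a closed neighbourhood of
$K$. Its monic Fekete polynomials $t_n$ have their zeros in $K'$, and
$\sup_{K'}|t_n|^{1/n}\to\Cp(K')$; see \cite[Section 5.5]{Ran}. Let $f_n$ be the
polynomial of degree less than $n$ that interpolates $f$ at these zeros. By
Hermite's formula, for $z\in K'$ and large $n$,
\[
f(z)-f_n(z)=\frac{t_n(z)}{2\pi i}\oint_{|\zeta|=\sqrt n}
\frac{f(\zeta)\,d\zeta}{t_n(\zeta)(\zeta-z)} .
\]
On the contour $|t_n|\ge(\sqrt n-C)^n$. By Stirling's formula,
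\[
\sup_{K'}|f-f_n|^2\le e^{o(n)}\Cp(K')^{2n}/n! .
\]
Cauchy's estimates transfer this bound to $\|u_f-u_{f_n}\|^2_{L_2(K)}$. Since
$\Cp(K')\to\Cp(K)$ as $K'$ shrinks to $K$, the bounds for $\delta_n$ follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:cartan}]
We recall the one-dimensional estimate \cite[Chapter I, Theorem 11]{Lev}. Let
$\varphi$ be holomorphic in $|t|\le2er$, with $\varphi(0)=1$, and let $0<\eta<1$.
Then
\[
\ln|\varphi(t)|\ge-\Bigl(2+\ln\frac{3e}{2\eta}\Bigr)\ln\max_{|t'|=2er}|\varphi(t')|
\]
for $|t|\le r$ outside a union of discs whose radii add up to at most $4\eta r$.

The point $g_*$ lies on the complexification of a real line through
$\operatorname{Re}g_*$. Apply the estimate on this complex line, with centre $g_*$,
with $r=2\rho_0$, and with a small absolute constant $\eta$. We obtain a real
point $g'$ with $|g'|\le2\rho_0$ and $\ln|\Phi(g')|\ge-CM$. Now apply the estimate
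on the complexification of each real line through $g'$, with centre $g'$ and
$r=3\rho_0$. All the discs involved lie in the ball $|g|<20\rho_0$. On each real
line, the points within distance $3\rho_0$ of $g'$ where
$\ln|\Phi|<-CM\ln(1/\eta)$ form a set of length at most $24\eta\rho_0$.
Integration in polar coordinates about $g'$ completes the proof.
\end{proof}

\end{document}
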